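\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\SU{{\sf{SU}}}
\def\SL{{\sf{SL}}}
\def\tr{{\sf{tr}}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inte}{int}

\title{Ergodic pseudo-Anosov maps on $\SU(2)$-character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a single mapping class can act ergodically on a non-abelian $\SU(2)$-character variety. For a set of boundary traces that is dense in an interval, some pseudo-Anosov class of the one-holed torus is Bernoulli on the whole relative character variety. The same proof gives automorphisms of real K3 surfaces that are Bernoulli on the whole real locus.
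\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be the one-holed torus and let $\alpha,\beta$ be free generators of $\pi_1(S)$. A representation $\rho:\pi_1(S)\to\SU(2)$ is determined up to conjugacy by $x=\tr\,\rho(\alpha)$, $y=\tr\,\rho(\beta)$ and $z=\tr\,\rho(\alpha\beta)$. Fixing the trace $\kappa$ of the boundary gives the relative character variety
$$X_\kappa=\{(x,y,z)\in[-2,2]^3 \mid x^2+y^2+z^2-xyz=\kappa+2\}.$$
For $-2<\kappa<2$ it is a smooth sphere of irreducible characters. The mapping class group acts on it through $\SL(2,\Z)$ and preserves the symplectic area. The pseudo-Anosov classes are the hyperbolic matrices.

Goldman \cite{Go} proved that the whole mapping class group is ergodic, on this surface and on the other orientable ones. Much work has since been devoted to smaller groups. Goldman and Xia \cite{GX} and Funar and March\'e \cite{FM} obtained ergodicity for groups generated by separating twists, and March\'e and Wolff \cite{MW} obtained topological transitivity for non-central normal subgroups. In the other direction, Saadi \cite{Sa} found groups containing pseudo-Anosov elements that preserve non-constant rational functions.

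The extreme case is that of a cyclic group: can one mapping class be ergodic? The question is raised in this form by Forni, Goldman, Lawton and Matheus \cite{FGLM}. On the abelian level $\kappa=2$ the answer is yes, because the action is a quotient of a linear action on a torus. For non-abelian characters, the results known to us are all negative. Brown \cite{Br} found elliptic periodic points near the level $\kappa=-2$, and KAM theory then gives levels on which a given hyperbolic element is not ergodic \cite{Br,FGLM}. We give a positive answer:

\begin{theorem}\label{Th1}
There is $\kappa_0>-2$ with the following property. For a dense set of $\kappa\in(-2,\kappa_0)$, some pseudo-Anosov class of $S$ acts on $X_\kappa$ as a Bernoulli diffeomorphism for the symplectic area, with non-zero Lyapunov exponents. In particular this class is ergodic and mixing on $X_\kappa$.
\end{theorem}

The class depends on $\kappa$. Our method produces countably many levels, and it does not treat closed surfaces. It does apply to the K3 surfaces of type $(2,2,2)$ whose real dynamics was studied by McMullen \cite{Mc}:

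\begin{theorem}\label{Th2}
There is $c_0>0$ such that, for a dense set of $c\in(0,c_0)$, the smooth K3 surface defined in $(\mathbb{P}^1)^3$ by
$$(1+x^2)(1+y^2)(1+z^2)-xyz=1+c$$
has a real automorphism that is Bernoulli on the whole real locus, for the canonical area.
\end{theorem}

The difficulty is to exclude every elliptic island, however small. This asks for more than positive metric entropy, which was only recently established for the standard map \cite{OAI,Sl}. Bernoulli diffeomorphisms of the sphere were first built by Katok \cite{Ka}, see also \cite{GK}. Gerber \cite{Ge} showed that such models persist under perturbations that keep a finite jet unchanged at the singular points. We follow this idea of conditional stability, but we have only the one parameter $\kappa$ at our disposal. We therefore build a model whose four singular points are \emph{generic} parabolic fixed points, each of which imposes a single condition. The sign changes of $X_\kappa$ reduce the four conditions to one.

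\subsection*{Organization of the paper:}
\begin{itemize}
\item In Section \ref{Model}, we construct the model by a surgery at the corners of a square-tiled sphere.
\item Section \ref{Cones} shows that the Bernoulli property holds along a hypersurface through the model. We use quadratic forms and cones in the manner of Lewowicz \cite{Le} and Wojtkowski \cite{W}, and a theorem of Katok and Burns \cite{KB}.
\item In Section \ref{Twists}, we approximate the model by mapping classes as $\kappa\to-2$.
\item In Section \ref{Examples}, we place mapping classes exactly on the hypersurface and prove Theorems \ref{Th1} and \ref{Th2}. The iterated commutators used there go back to Ghys \cite{Gh}, and were applied to these cubic surfaces by Rebelo and Roeder \cite{RR}. The successive corrections are in the spirit of the Solovay--Kitaev algorithm \cite{DN}.
\end{itemize}

\section{Cusps on a square-tiled sphere}\label{Model}

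\subsection{The cusp}
On the plane with coordinates $(a,b)$ and area form $da\wedge db$, consider the Hamiltonian vector field
$$Y_1=b\,\partial_a+a^2\partial_b,\qquad H=\tfrac12b^2-\tfrac13a^3 .$$
Each non-zero level of $H$ is one orbit. The zero level consists of the origin, an incoming branch ($b<0$) and an outgoing branch ($b>0$). Let $\delta_t(a,b)=(t^2a,t^3b)$. A function or a form has \emph{weight} $k$ if $\delta_t^*$ multiplies it by $t^k$ for $t>0$. The function $R=(a^6+b^4)^{1/12}$ has weight $1$, and differentiation along $Y_1$ raises weights by $1$.

\begin{lemma}\label{GQ}
On $\R^2\setminus\{0\}$ there are a smooth function $G$ of weight $13$ and a smooth field of quadratic forms $Q$ of weight $11$ such that $Y_1G>0$ and $\mathcal{L}_{Y_1}Q-\frac12dH^2$ is positive definite. The map $(G,H)$ is a diffeomorphism of $\R^2\setminus\{0\}$, and it extends to a homeomorphism fixing $0$.
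\end{lemma}

\begin{proof}
The derivative of $b|b|^{10/3}$ along $Y_1$ is non-negative and vanishes only on the two axes. The derivative of $ba^2R^6+ab^3R^2$ is positive on both axes. Adding a small multiple of the second function to the first gives a $C^1$ function of weight $13$ with positive derivative. We obtain $G$ by smoothing it on the circle $\{R=1\}$ and extending by homogeneity.

The form $\lambda=2a\,db-3b\,da$ satisfies $\mathcal{L}_{Y_1}\lambda=-dH$. Put $\theta=dG/Y_1G$ and $Q=-\lambda\,dH+\eta\,G\theta^2$, with $\eta>0$. Then
$$\mathcal{L}_{Y_1}Q-\tfrac12dH^2=\tfrac12dH^2+\eta\,\mathcal{L}_{Y_1}(G\theta^2).$$
The kernel of $dH$ is spanned by $Y_1$, and $\mathcal{L}_{Y_1}(G\theta^2)$ takes the value $Y_1G>0$ on $Y_1$. For small $\eta$ the sum is therefore positive definite along $\{R=1\}$, hence everywhere.

The map $(G,H)$ is a local diffeomorphism because $Y_1G>0$. It is injective, because $G$ increases along orbits and, by homogeneity, has opposite signs on the two branches. Homogeneity also shows that it is a proper map of the punctured plane and that it extends to $0$.
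\end{proof}

\subsection{The surgery}
Let $L$ be a large number. Let $P$ be the quotient of the torus $\R^2/L\Z^2$, with coordinates $(p,q)$, by $\pm1$. It is a sphere tiled by two squares, with four corners of angle $\pi$. The translations by half-periods form a group $V\simeq(\Z/2)^2$ that permutes the corners freely. The matrix
$$B=\begin{pmatrix}1&2\\2&5\end{pmatrix}$$
acts on $P$, fixes the corners and commutes with $V$. Away from the corners we use the cone field $\mathcal{C}=\{dp\,dq\geq0\}$. Inclusions of cones always refer to non-zero vectors.

A neighborhood of a corner, of size comparable to $L$, is isometric to a part of $\R^2/\pm1$. In orthonormal eigen-coordinates $(u,s)$, the map $B$ is the time $\frac12$ map of $Y_0=\nu(u\partial_u-s\partial_s)$, for some $\nu>0$. The $u$-direction lies in $\inte\mathcal{C}$ and the $s$-direction lies outside $\mathcal{C}$. The matrix $\log B$ has positive off-diagonal entries, so the flow of $Y_0$ sends $\mathcal{C}$ into $\inte\mathcal{C}$ at all positive times.

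The coordinates $w=u^2-s^2$ and $H=\nu us$ identify $\R^2/\pm1$ with a plane. By Lemma \ref{GQ}, the coordinates $w=G$ and $H$ identify the cusp plane with the same plane. In both cases the vector field and the area form read
$$Y_i=\rho_i^{-1}\partial_w,\qquad \rho_i\,dw\wedge dH\qquad(i=0,1),$$
with $\rho_i$ smooth and positive off the origin. Fix $h>0$ so small that, for $|H|\le h$, we have $Y_0\in\inte\mathcal{C}$ where $w\geq1$ and $Y_0\notin\mathcal{C}$ where $w\leq-1$. Let $K$ be the box $\{|w|\leq1,\ |H|\leq h\}$.

\begin{lemma}\label{Delay}
There is a smooth positive function $\rho$ on the punctured plane, equal to $\rho_1$ near the origin and to $\rho_0$ outside a compact subset of $\inte K$, such that the delay $\Delta(H)=\int(\rho-\rho_0)\,dw$ satisfies $H\Delta'(H)\leq0$ for all $H\neq0$.
\end{lemma}

\begin{proof}
Start with any such interpolation between $\rho_1$ and $\rho_0$. For a small $w_0$, put $I_i(H)=\int_{-w_0}^{w_0}\rho_i\,dw$. Near $H=0$, the delay differs from $I_1-I_0$ by a smooth function.

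From $\rho_0^{-1}=2\sqrt{\nu^2w^2+4H^2}$ we see that $HI_0'$ is bounded. The function $\rho_1=1/Y_1G$ has weight $-14$, so $13w\partial_w\rho_1+6H\partial_H\rho_1=-14\rho_1$. Integrating by parts gives
$$6HI_1'=-I_1-13\,[w\rho_1]_{-w_0}^{w_0}\leq-I_1 .$$
The crossing time $I_1$ tends to infinity as $H\to0$. Hence $H\Delta'<0$ for small $H\neq0$, and the required inequality can fail only on a compact subset of $\{0<|H|<h\}$.

Now add to $\rho$ a product $k_1(w)k_2(H)$ of non-negative smooth functions. Take $k_1$ of integral $1$ and supported in $(\frac12,1)$. Take $k_2$ supported in $(-h,h)$, with $Hk_2'\leq0$ everywhere and $Hk_2'$ sufficiently negative on that compact set. This adds $k_2$ to $\Delta$ and proves the lemma.
\end{proof}

At each corner, we replace the area form by $\rho\,dw\wedge dH$ and take $(a,b)$ as a smooth chart. This gives a smooth sphere $\Sigma$ with a $V$-invariant area form. We call its four special points the \emph{cusps}. The time $\frac12$ map of $Y=\rho^{-1}\partial_w$ agrees with $B$ outside a compact set that does not depend on $L$. For large $L$ it therefore extends by $B$ to an area-preserving diffeomorphism of $\Sigma$ commuting with $V$. Let $F_0$ be the \emph{square} of this diffeomorphism. Near each cusp, $F_0$ is the time one map of $Y_1$.

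Let $U$ be the complement of the four boxes. It is open and connected, and for large $L$ it has more than half of the total area.

\subsection{The model on the round sphere}
Let $V$ act on the unit sphere $\mathbb{S}^2\subset\R^3$ by changing two signs. The six points on the coordinate axes will be called the \emph{poles}. Let $\varphi=\arg(y+iz)$. A function $g$ has Hamiltonian vector field $Z_g=g_x\partial_\varphi-g_\varphi\partial_x$. For $V$-invariant $g$, set
$$\chi(g)=\sum_{\text{poles }e}g(e)-6\,\overline{g},$$
where $\overline{g}$ is the mean of $g$. This Calabi-type functional is unchanged when $g$ is composed with an area-preserving diffeomorphism commuting with $V$.

\begin{definition}
We denote by $\mathcal{H}$ the group of time one maps of smooth time-dependent $V$-invariant Hamiltonians $g_t$ with $\chi(g_t)=0$ for all $t$.
\end{definition}

These are the maps that we will approximate by mapping classes, so we must modify $F_0$ to make it lie in $\mathcal{H}$.

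We first identify $\Sigma$ with $\mathbb{S}^2$, respecting $V$ and the normalized areas. Fix $d$, independent of $L$, such that the cylinder $\{d\leq q\leq L/2-d\}$ misses the boxes. On this cylinder put $\varphi=2\pi p/L$ and $x=c\,(q-L/4)$, where $c>0$ is dictated by the areas. The complement consists of two discs exchanged by $V$. Each disc is preserved by an involution of $V$ that has one fixed point in it. We extend the identification equivariantly over one disc, by linearizing the involution near its fixed point and extending over the quotient of the remaining annulus. We then correct the area by Moser's lemma and transport the result to the other disc. For large $L$, the caps $\{|x|>9/10\}$ contain all the $Y$-trajectories of duration one that meet the boxes. We now fix such an $L$.

Let $g(x)$ be a smooth even convex function whose derivative is a constant in $2\pi\Z$ for $x\geq9/10$. Its time one map $T(x,\varphi)=(x,\varphi+g'(x))$ is the identity on the caps. On the cylinder it is a non-negative shear, so it sends $\mathcal{C}$ into $\mathcal{C}$.

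\begin{prop}\label{F}
We can choose $g$ so that $F=T\circ F_0$ belongs to $\mathcal{H}$. Moreover $D_mF^n(\mathcal{C})\subset\inte\mathcal{C}$ whenever $n\geq1$ and both $m$ and $F^n(m)$ lie in $\overline{U}$.
\end{prop}

\begin{proof}
We recall why the square of an orientation-preserving diffeomorphism $f$ commuting with $V$ is equivariantly isotopic to the identity. Let $\mu$ be the Beltrami coefficient of $f$. Solving the Beltrami equation for $t\mu$ gives a smooth path $f_t$ from $\id$ to $f$, and each $f_t$ conjugates $V$ into the M\"obius group. All embeddings of $V$ in that group are conjugate, and each image is its own centralizer. After composing with a path of M\"obius maps, $f_t$ therefore commutes with $V$ and ends at $vf$ for some $v\in V$. Then $f_t^2$ ends at $f^2$.

By Moser's lemma, $F_0$ is thus the time one map of some $V$-invariant Hamiltonian. A direct computation gives
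$$\chi(g)=\int_0^1(1-t)(3t-1)\,g''(t)\,dt .$$
Here $g''$ can be any non-negative smooth function supported in $(0,9/10)$ with integral in $2\pi\Z$. The kernel changes sign at $1/3$, so $\chi(g)$ can be any real number. We choose $g$ so that $F$ is generated by a Hamiltonian $g_t$ with $\int_0^1\chi(g_t)\,dt=0$. Let $\psi^t$ be the flow of an invariant function with $\chi=1$, and put $c(t)=\int_0^t\chi(g_{t'})\,dt'$. Composing the isotopy on the left with $\psi^{-c(t)}$ keeps its endpoint and makes $\chi$ vanish at all times. So $F\in\mathcal{H}$.

For the second statement it is enough to treat first returns to $\overline{U}$. If the step from $m$ does not follow a trajectory meeting the interior of a box, then $n=1$, $DF_0=\pm B^2$, and the claim is clear. Otherwise the trajectory crosses a box from $w\leq-1$ to $w\geq1$, at a level $0<|H|<h$, and $T$ plays no role. Write $\phi^t$ for the flow of $Y_0$. Near $m$ we have $F^n=\phi^{\,n-\Delta(H)}$, with $n-\Delta(H)>0$. Hence
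$$DF^n(v)=D\phi^{\,n-\Delta}(v)-\Delta'(H)\,dH(v)\,Y_0(F^n(m)).$$
Lift the trajectory to $\{u>0\}$, and take $v$ in the convex half $\mathcal{C}_+$ of $\mathcal{C}$ that contains $\partial_u$. At $m$, the kernel $\R Y_0$ of $dH$ misses $\mathcal{C}$. So $dH(v)$ has the sign of $dH(\partial_u)=\nu s$, which is the sign of $H$. By Lemma \ref{Delay}, the second term is a non-negative multiple of $Y_0(F^n(m))\in\mathcal{C}_+$. The first term lies in $\inte\mathcal{C}_+$, and so does the sum.
\end{proof}

\section{A hypersurface of Bernoulli maps}\label{Cones}

We use the following special case of the criterion of Katok and Burns \cite[Section 4]{KB}.

\begin{theorem}[Katok--Burns]\label{KB}
Let $f$ be a smooth diffeomorphism of a closed surface, preserving a smooth area form. Let $U$ be a connected open set such that $f(U)\cap U\neq\emptyset$ and $\bigcup_{n\in\Z}f^n(U)$ has full measure. Suppose that there are continuous fields of closed cones $\mathcal{C}'\subset\inte\mathcal{C}''$ near $\overline U$ such that $D_mf^n(\mathcal{C}'')\subset\mathcal{C}'$ whenever $n\geq1$ and $m,f^n(m)\in U$. Then $f$ is Bernoulli and has non-zero Lyapunov exponents.
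\end{theorem}

Let $\mathcal{U}$ be a small $C^3$-neighborhood of $F$ among the smooth diffeomorphisms of $\mathbb{S}^2$ that commute with $V$. Fix a small closed rectangle $\Omega$ centered at one cusp, in the chart $(a,b)$. There
$$F(a,b)=\big(a+b+O_2,\ b+a^2+ab+\tfrac13b^2+O_3\big),$$
where $O_k$ stands for terms of order at least $k$. For $f=(f_1,f_2)\in\mathcal{U}$, the equation $f_1(a,b)=a$ defines a graph $b=b_f(a)$ over a fixed small interval around $0$. The function
$$a\longmapsto f_2(a,b_f(a))-b_f(a)$$
equals $a^2+O(a^3)$ when $f=F$. It therefore has a unique non-degenerate minimum, reached at a point $m_f$ of the graph.

\begin{definition}
We denote by $\sigma(f)$ the value of this minimum.
\end{definition}

Implicit differentiation shows that, along a smooth family of maps,
\begin{equation}\label{dsigma}
\dot\sigma=\xi_f\big(\dot f(m_f)\big),\qquad \xi_f=db-\frac{\partial_bf_2-1}{\partial_bf_1}(m_f)\,da .
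\end{equation}
Both $m_f$ and $\xi_f$ are Lipschitz functions of $f$ for the $C^3$ norm, and $\xi_F=db$. Consequently, in the chart,
\begin{equation}\label{taylor}
\sigma(\tilde f)=\sigma(f)+\xi_f\big(\tilde f(m_f)-f(m_f)\big)+O(\|\tilde f-f\|_{C^3}^2).
\end{equation}

\begin{theorem}\label{Stable}
If $\mathcal{U}$ is small enough, every $f\in\mathcal{U}$ that preserves a smooth area form and satisfies $\sigma(f)=0$ is Bernoulli and has non-zero Lyapunov exponents.
\end{theorem}

\begin{proof}
\emph{Near the cusps.} Since $\sigma(f)=0$, the point $m_f$ is fixed, and $Df$ fixes the tangent vector to the graph at $m_f$. The determinant is $1$, so $D_{m_f}f$ is unipotent. Take affine coordinates centered at $m_f$ with basis $(Df-I)\partial_b,\ \partial_b$, and rescale them by a common factor so that
$$f(a,b)=(a+b+E_1,\ b+a^2+E_2).$$
Here $E_1$ and $E_2$ have zero $1$-jet at $0$, $\partial_a^2E_2(0)=0$, and the $C^3$ norms are uniformly bounded. This change of coordinates tends to the identity as $f\to F$. Taylor's formula gives
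$$\delta_t^{-1}\circ f\circ\delta_t=\id+tY_1+O(t^2)$$
in the $C^1$ norm near $\{R=1\}$, uniformly in $f$.

Let $G_f$ and $Q_f$ be the objects of Lemma \ref{GQ} read in the new coordinates, and transported to the other cusps by $V$. By homogeneity, there is an open neighborhood $W$ of the four cusps, independent of $f$, on which
\begin{equation}\label{mono}
G_f\circ f>G_f\qquad\text{and}\qquad f^*Q_f-Q_f\ \text{ is positive definite},
\end{equation}
except at the four fixed points $V m_f$.

The cusps are the only points whose whole $F$-orbit stays in the boxes. By compactness, for $f$ close to $F$, every $f$-orbit avoiding $U$ stays in $W$. By \eqref{mono} and Poincar\'e recurrence, such orbits form a null set. Thus $\bigcup f^n(U)$ has full measure. Also $F(U)$ meets $U$ for reasons of area, so $f(U)$ meets $U$.

\emph{The cone condition.} We claim that there are constant cones with $\mathcal{C}'\subset\inte\mathcal{C}$ and $\mathcal{C}\subset\inte\mathcal{C}''$ such that, for $f$ close to $F$, every first return to $\overline{U}$ sends $\mathcal{C}''$ into $\mathcal{C}'$. Theorem \ref{KB} then concludes the proof.

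Suppose that the claim fails. Then there are maps $f_j\to F$ as in the statement, points $m_j\in\overline{U}$ with first return times $n_j$, and vectors $v_j$ at $m_j$, such that:
\begin{itemize}
\item $m_j\to m$ and $f_j^{n_j}(m_j)\to m'$;
\item the direction of $v_j$ tends to that of a vector $v\in\mathcal{C}$;
\item the direction of $Df_j^{n_j}v_j$ tends to that of a vector $v'\notin\inte\mathcal{C}$.
\end{itemize}
By Proposition \ref{F}, the sequence $n_j$ has no bounded subsequence. So all forward $F$-iterates of $m$ and all backward $F$-iterates of $m'$ lie in the boxes. This places $m$ on an incoming branch and $m'$ on an outgoing branch.

The kernel of $dH$ is the $s$-direction at $m$ and the $u$-direction at $m'$. Hence $dH(v)\neq0$ and $dH(v')\neq0$. The form $dH$ is invariant, and near the cusp each iterate of $F$ increases $Q$ by at least $\frac12dH^2$. For every large $k$ we get
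$$Q(DF^kv)>0>Q(DF^{-k}v').$$

If $k$ is large enough, then for all large $j$ the points $f_j^i(m_j)$ with $k\leq i\leq n_j-k$ lie in $W$. Indeed, otherwise a diagonal subsequence would converge to a point outside $W$ whose whole $F$-orbit stays in the boxes. Fix such a $k$. For large $j$, continuity gives
$$Q_{f_j}(Df_j^{k}v_j)>0>Q_{f_j}(Df_j^{n_j-k}v_j).$$
This contradicts \eqref{mono}.
\end{proof}

\section{Dehn twists and Hamiltonian flows}\label{Twists}

We treat the two theorems together. Let $N$ be one of the functions
$$x^2+y^2+z^2-xyz,\qquad (1+x^2)(1+y^2)(1+z^2)-xyz-1 .$$
It is quadratic in $x$. Exchanging the two roots defines an involution $\iota_x$ of $\R^3$, which replaces $x$ by $yz-x$ in the first case and by $\frac{yz}{(1+y^2)(1+z^2)}-x$ in the second. Define $\iota_y$ and $\iota_z$ likewise, and let $\Gamma$ be the group generated by
$$\tau_x=(\iota_z\iota_y)^2,\qquad \tau_y=(\iota_x\iota_z)^2,\qquad \tau_z=(\iota_y\iota_x)^2 .$$
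In the first case, the Dehn twist along $\alpha$ acts by $(x,y,z)\mapsto(x,z,xz-y)$, and $\tau_x$ is its fourth power. The same holds for the curves $\beta$ and $\alpha\beta$, so $\Gamma$ consists of mapping classes.

For small $c>0$, let $S_c$ be the small sphere around the origin on which $N=c$. The group $\Gamma$ commutes with $V$ and fixes the coordinate axes pointwise. It preserves $S_c$ and the area form $dx\wedge dy\wedge dz/dN$.

Let $r$ be the Euclidean radius and $\zeta=y+iz$. In the coordinates $(r,x,\varphi)$, put $\{g,k\}=Z_gk=g_xk_\varphi-g_\varphi k_x$. This is the Poisson bracket on $\R^3$ given by $\{x,y\}=-z$ and its cyclic permutations. In both cases, expanding at the origin gives $\tau_x(x,y,z)=(x,\,y-2xz,\,z+2xy)+O_3$. In other words,
\begin{equation}\label{euler}
\tau_x^\varepsilon(m):=\varepsilon^{-1}\tau_x(\varepsilon m)=m+\varepsilon Z_{x^2}(m)+O(\varepsilon^2),
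\end{equation}
and similarly for $y$ and $z$. On any fixed ball of $\mathbb{C}^3$, these maps are holomorphic for small $\varepsilon$ and the estimate is uniform.

\begin{lemma}\label{Lie}
Let $\mathfrak{L}$ be the Lie algebra generated by $x^2,y^2,z^2$.
\begin{enumerate}
\item On $\mathbb{S}^2$, every $V$-invariant polynomial $g$ with $\chi(g)=0$ is the sum of a constant and an element of $\mathfrak{L}$.
\item The polynomial $(r^2-1)\,x^5yz$ belongs to $\mathfrak{L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply $\{x^2,\cdot\}=2x\partial_\varphi$ repeatedly to $y^2-z^2=\re\zeta^2$. This shows that $\mathfrak{L}$ contains $x^i\re\zeta^2$ for even $i$ and $x^j\im\zeta^2$ for odd $j$. Put $P_n=\partial_x\big(x^n(r^2-x^2)^2\big)$, the derivative being taken at fixed $r$. Then
$$\{x^i\re\zeta^2,\ x^j\im\zeta^2\}=P_{i+j}+(i-j)\,x^{i+j-1}\re\zeta^4 .$$
Comparing $(i,j)=(0,n)$ with $(2,n-2)$, we get $P_n\in\mathfrak{L}$ for odd $n\geq3$.

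Next, $\{P_n,x^i\re\zeta^2\}=-2x^i(\partial_xP_n)\im\zeta^2$, and
$$10x^2\,\partial_xP_3-3\,\partial_xP_5=-148\,r^2x^5+204\,x^7 .$$
Hence $r^2x^5\im\zeta^2\in\mathfrak{L}$, which gives (2).

Now restrict to $\mathbb{S}^2$, and let $\mathfrak{L}_1$ be spanned by $\mathfrak{L}$ and the constants. Invariant functions are critical at the poles and brackets have mean zero, so $\chi$ vanishes on brackets. It also vanishes on $1,x^2,y^2,z^2$, hence on $\mathfrak{L}_1$, while $\chi(x^4)=4/5$. It is thus enough to show that $\mathfrak{M}=\mathfrak{L}_1+\R x^4$ contains all invariant polynomials.

These form the sum of the spaces $\mathcal{P}_l$, for $l=0,2,4,\dots$, where $\mathcal{P}_l$ is spanned by the $x^i\re\zeta^l$ with $i$ even and the $x^j\im\zeta^l$ with $j$ odd. Since $P_n$ is even of degree $n+3$ in $x$, we have $\mathcal{P}_0\subset\mathfrak{M}$. We have already seen that $\mathcal{P}_2\subset\mathfrak{M}$.

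Suppose that $\mathcal{P}_0,\dots,\mathcal{P}_l\subset\mathfrak{M}$, with $l\geq2$. For odd $j$ we have $\chi(x^j\im\zeta^l)=0$, so $x^j\im\zeta^l\in\mathfrak{L}_1$. The identity
$$\{\re\zeta^2,\ x^j\im\zeta^l\}\equiv-j\,x^{j-1}\re\zeta^{l+2}\pmod{\mathcal{P}_{l-2}}$$
gives $x^{j-1}\re\zeta^{l+2}\in\mathfrak{M}$. The operator $\{x^2,\cdot\}$ preserves $\mathfrak{M}$, so $x^j\im\zeta^{l+2}\in\mathfrak{M}$ too. Thus $\mathcal{P}_{l+2}\subset\mathfrak{M}$, and (1) follows by induction.
\end{proof}

Let $\mathcal{D}$ be the group of smooth diffeomorphisms of the shell $\{\frac12\leq r\leq2\}$ that preserve $r$ and commute with $V$. For $\gamma\in\mathcal{D}$, let $\gamma_r(m)=\gamma(rm)/r$ be the induced map of $\mathbb{S}^2$. The maps
$$\Theta_\varepsilon(m)=\varepsilon^{-1}\sqrt{N(\varepsilon m)}\;\frac{m}{|m|}$$
tend to the identity in $C^\infty$ near the shell as $\varepsilon\to0$. Rescaling $\Gamma$ as in \eqref{euler} and conjugating by $\Theta_\varepsilon$ gives a subgroup $\Gamma_\varepsilon\subset\mathcal{D}$. Its action on the sphere of radius $r$ is the action of $\Gamma$ on $S_{\varepsilon^2r^2}$. Finally, let $\mathcal{G}\subset\mathcal{D}$ be the $C^\infty$-closure of the group generated by the flows of $x^2$, $y^2$ and $z^2$.

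\begin{prop}\label{Approx}
The group $\mathcal{G}$ has the following properties.
\begin{enumerate}
\item It contains the flow of every element of $\mathfrak{L}$.
\item For each $r$, the $C^\infty$-closure of $\{\gamma_r\mid\gamma\in\mathcal{G}\}$ contains $\mathcal{H}$.
\item For each $\gamma\in\mathcal{G}$ and each $k$, the $C^k$-distance from $\gamma$ to $\Gamma_\varepsilon$ tends to $0$ with $\varepsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (1) follows from the product formulas for the flow of a sum and of a bracket.

An element of $\mathcal{H}$ is a limit of products of time one maps of autonomous invariant Hamiltonians with $\chi=0$. Each such Hamiltonian is a $C^\infty$-limit of invariant polynomials with $\chi=0$. So Lemma \ref{Lie} gives (2) for $r=1$. Changing $r$ only multiplies the speeds of the three generating flows by $r$, so (2) holds for all $r$.

By \eqref{euler} and Euler's method, $(\tau_x^\varepsilon)^{\lfloor t/\varepsilon\rfloor}$ converges in $C^\infty$ to the time $t$ map of $x^2$, and likewise for $y$ and $z$. The elements of $\mathcal{D}$ satisfying (3) form a closed subgroup, which therefore contains $\mathcal{G}$.
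\end{proof}

\section{Ergodic mapping classes}\label{Examples}

We first find a family in $\mathcal{G}$ that crosses the hypersurface $\{\sigma=0\}$ transversally. Let $\psi^t$ be the flow of $x^5yz$ on $\mathbb{S}^2$. The cusps are not poles, and equivariant Hamiltonian diffeomorphisms act transitively on the non-zero tangent vectors based away from the poles. They also normalize $\mathcal{H}$. After conjugating $F$ and its chart by one of them, we may therefore assume that $db(Z_{x^5yz})\neq0$ at the cusp. By \eqref{dsigma}, the function $t\mapsto\sigma(\psi^{2t}F)$ then has a simple zero at $t=0$.

\begin{lemma}\label{Cross}
There are $\Phi\in\mathcal{G}$ and $r_0\in(\frac12,2)$ such that $\Phi_{r_0}\in\mathcal{U}$ and $r\mapsto\sigma(\Phi_r)$ has a simple zero at $r_0$.
\end{lemma}

\begin{proof}
By Propositions \ref{F} and \ref{Approx}, there is $\Psi\in\mathcal{G}$ with $\Psi_1$ so close to $F$ that $t\mapsto\sigma(\psi^{2t}\Psi_1)$ still has a simple zero near $0$. Let $\Phi$ be $\Psi$ followed by the time $M$ map of $(r^2-1)x^5yz$. It belongs to $\mathcal{G}$ by Lemma \ref{Lie}. As $M\to\infty$, the family $\Phi_{1+t/M}$ converges to $\psi^{2t}\Psi_1$, together with all derivatives in $t$ and in the point. By \eqref{dsigma}, the simple zero persists for large $M$.
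\end{proof}

Together with Proposition \ref{Approx}(3) and the intermediate value theorem, this already gives infinitely many levels carrying a Bernoulli element. To obtain a dense set of levels, we need arbitrarily fine corrections for a fixed $\varepsilon$. For $g\in\mathcal{D}$, write $|g|=\|g-\id\|_{C^4}$. Displacements near $\Omega$ are read in the chart $(a,b)$.

\begin{lemma}\label{Small}
There are $\varepsilon_0,\eta_0>0$ with the following property. For all positive $\varepsilon<\varepsilon_0$ and $\eta<\eta_0$, every $m\in\Omega$ and every unit covector $\xi$, some $g\in\Gamma_\varepsilon$ satisfies
$$0<|g|\leq\eta^2\qquad\text{and}\qquad|\xi(g_{r_0}(m)-m)|\geq\eta^{1/4}|g| .$$
\end{lemma}

\begin{proof}
All constants below are independent of $\varepsilon$, $n$, $m$ and $\xi$, and $\varepsilon$ is small.

\emph{Iterated commutators.} Let $M=\lfloor\varepsilon^{-1/2}\rfloor$, and start with the triple
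$$\tau_y^\varepsilon,\qquad\tau_z^\varepsilon,\qquad[(\tau_y^\varepsilon)^M,(\tau_z^\varepsilon)^M].$$
On the complex ball of radius $5$ these maps have the form $\id+\varepsilon Z+o(\varepsilon)$, where $Z$ is respectively $Z_{y^2}$, $Z_{z^2}$ and $\pm[Z_{y^2},Z_{z^2}]$. Define further triples by the rule
$$(g_1,g_2,g_3)\longmapsto([g_2,g_3],[g_3,g_1],[g_1,g_2]).$$
Suppose that two holomorphic maps move the points of a ball by at most $d$, and let $t\geq10d$. By the Cauchy estimates, their commutator is defined on the ball whose radius is smaller by $t$, and it moves points by at most $Cd^2/t$. Take $t=2^{-n}$ at step $n$. By induction, the $n$-th triple moves the points of the ball of radius $3$ by at most $(C\varepsilon)^{2^n}$, for a larger $C$. Viewed in $\Gamma_\varepsilon$, it therefore satisfies
$$|g_i|\leq A_n:=(C_1\varepsilon)^{2^n}.$$

\emph{A lower bound at a pole.} The maps $(g_i)_{r_0}$ fix the pole $e=(1,0,0)$, and their derivatives at $e$ lie in $\SL(2,\R)$. Identify $\mathfrak{sl}(2,\R)$ with $\R^3$ so that the bracket is the cross product followed by a reflection. Let $\Lambda_n$ be the $3\times3$ matrix formed by the logarithms of the three derivatives, and let $\ell_n$ be its least singular value.

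The linear parts of $Z_{y^2}$ and $Z_{z^2}$ at the pole are $-2r_0\,y\partial_z$ and $2r_0\,z\partial_y$. Together with their bracket they form a basis, so $\ell_0\geq\varepsilon/C$. Up to the reflection, $\Lambda_{n+1}$ is the cofactor matrix of $\Lambda_n$ plus $O(A_n^3)$. Hence $\ell_{n+1}\geq\ell_n^2-CA_n^3$. For small $\varepsilon$, induction gives
$$\ell_n\geq2B_n,\qquad B_n:=(\varepsilon/C_2)^{2^n}.$$

Use a chart centered at $e$. For a unit vector $v$ and a unit covector $\xi'$, the linear form $E\mapsto\xi'(Ev)$ on $\mathfrak{sl}(2,\R)$ has norm bounded below. By Taylor's formula there is thus $c_1>0$ with the following property. If $|v|\leq c_1B_n/A_n$ and $\xi'$ is any covector, then some member of the $n$-th triple satisfies
\begin{equation}\label{pole}
|\xi'((g_i)_{r_0}(v)-v)|\geq c_1B_n\,|\xi'|\,|v| .
\end{equation}

\emph{Moving $m$ to the pole.} The value of $\chi$ can be corrected by changing a Hamiltonian on any small invariant open set. So $\mathcal{H}$ is transitive on the complement of the poles, and its derivatives at $e$ fill $\SL(2,\R)$. By Proposition \ref{Approx} and compactness, there are a disc $D$ around $e$, independent of $\varepsilon$, and a finite subset of $\Gamma_\varepsilon$ such that, on the sphere of radius $r_0$:
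\begin{itemize}
\item each point of $\Omega$ is sent into $D\setminus\{e\}$ by one of its elements;
\item each point of $D$ is brought at least twice as close to $e$ by one of its elements.
\end{itemize}
These elements approximate fixed elements of $\mathcal{G}$. So they and their inverses are bounded in $C^6$ independently of $\varepsilon$.

Apply them successively to $m$, and stop as soon as the distance to $e$ is at most $c_1B_n/A_n$. This takes $O(2^n)$ steps. We obtain $\gamma\in\Gamma_\varepsilon$ with $\|\gamma^{\pm1}\|_{C^6}\leq C^{2^n}$, such that $v=\gamma_{r_0}(m)$ satisfies $C^{-2^n}\leq|v|\leq c_1B_n/A_n$. Let $\xi'$ be the covector obtained by transporting $\xi$ to $v$. Choose $g_i$ as in \eqref{pole}, and put $g=\gamma^{-1}g_i\gamma$. Then $|g|\leq C^{2^n}A_n$, and
$$\xi(g_{r_0}(m)-m)=\xi'((g_i)_{r_0}(v)-v)+O(C^{2^n}A_n^2).$$
The error has twice the power of $\varepsilon$ of the lower bound \eqref{pole}. For small $\varepsilon$ and all $n$ we therefore get
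$$|g|\leq(C_3\varepsilon)^{2^n},\qquad|\xi(g_{r_0}(m)-m)|\geq(\varepsilon/C_3)^{2^n}.$$

Take the least $n$ with $(C_3\varepsilon)^{2^n}\leq\eta^2$. It remains to check that $C_3^{2^{n+1}}\leq\eta^{-1/4}$. If $n=0$, this holds for small $\eta_0$. If $n\geq1$, then $(C_3\varepsilon)^{2^n}>\eta^4$, and it holds as soon as $C_3^2\leq(C_3\varepsilon_0)^{-1/16}$.
\end{proof}

\begin{prop}\label{Main}
There is $c_0>0$ such that, for a dense set of $c\in(0,c_0)$, some element of $\Gamma$ is Bernoulli on $S_c$, with non-zero Lyapunov exponents.
\end{prop}

\begin{proof}
By Lemma \ref{Cross} and \eqref{dsigma}, there are $\delta,c_2>0$ and an open interval $J\ni r_0$ with the following property. Every $\gamma\in\mathcal{D}$ with $\|\gamma-\Phi\|_{C^4}<\delta$ satisfies
\begin{equation}\label{slope}
\gamma_r\in\mathcal{U}\quad\text{and}\quad|\partial_r\sigma(\gamma_r)|\geq c_2\qquad\text{for all }r\in J .
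\end{equation}
We show that for every small $\varepsilon$, the number $|\sigma(\gamma_{r_0})|$ can be made arbitrarily small with $\gamma\in\Gamma_\varepsilon$ in this ball.

Let $\gamma$ be such an element, put $f=\gamma_{r_0}$, and suppose that $\eta=|\sigma(f)|$ is small and non-zero. Apply Lemma \ref{Small} at the point $m=f(m_f)$, with the covector $\xi_f/|\xi_f|$. Let $k$ be the integer nearest to $-\sigma(f)/\xi_f(g_{r_0}(m)-m)$. Then $|k|\,|g|=O(\eta^{3/4})$. It follows that
$$|g^k|=O(\eta^{3/4}),\qquad g_{r_0}^k(m)-m=k\,(g_{r_0}(m)-m)+O(\eta^{3/2}).$$
By \eqref{taylor}, the element $g^k\gamma\in\Gamma_\varepsilon$ satisfies
$$|\sigma((g^k\gamma)_{r_0})|=O(\eta^{3/2}),\qquad\|g^k\gamma-\gamma\|_{C^4}=O(\eta^{3/4}).$$
The constants do not depend on $\varepsilon$ or $\gamma$. So there is $\eta_1>0$ such that, starting within $\delta/2$ of $\Phi$ and with $\eta<\eta_1$, each step at least halves $\eta$ and the total displacement stays below $\delta/2$. By Proposition \ref{Approx}(3), such a starting element exists in $\Gamma_\varepsilon$ for every $\varepsilon$ below some $\varepsilon_1\in(0,\varepsilon_0)$.

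Fix $\varepsilon<\varepsilon_1$. By \eqref{slope}, we now find $\gamma\in\Gamma_\varepsilon$ and $r\in J$, arbitrarily close to $r_0$, with $\sigma(\gamma_r)=0$. The map $\gamma_r$ preserves a smooth area form, so Theorem \ref{Stable} applies to it. Thus an element of $\Gamma$ is Bernoulli on $S_{\varepsilon^2r^2}$. The closure of the set of such levels contains $\varepsilon^2r_0^2$ for every $\varepsilon<\varepsilon_1$, and we take $c_0=\varepsilon_1^2r_0^2$.
\end{proof}

\subsection{The one-holed torus}(Proof of Theorem \ref{Th1})

Take $N=x^2+y^2+z^2-xyz$. For $\kappa$ close to $-2$ we have $X_\kappa=S_{\kappa+2}$, and the symplectic form is a constant multiple of $dx\wedge dy\wedge dz/dN$ \cite{Go}. Proposition \ref{Main} gives a Bernoulli mapping class for a dense set of $\kappa\in(-2,-2+c_0)$.

If this class were not pseudo-Anosov, one of its powers would fix an essential non-peripheral simple closed curve. That power would preserve the trace of the curve, which is not constant on $X_\kappa$. This is impossible, since all non-trivial powers of a Bernoulli map are ergodic. \qed

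\subsection{Real K3 surfaces}(Proof of Theorem \ref{Th2})

Take the second function $N$. It has finitely many critical values on $\mathbb{C}^3$, so the affine surface $\{N=c\}$ is smooth for small $c>0$. In the coordinate $x'=1/x$, its equation becomes
$$(1+x'^2)(1+y^2)(1+z^2)-x'yz-(1+c)x'^2=0 .$$
A singular point with $x'=0$ would need $1+y^2=1+z^2=yz=0$, which is impossible. Where $x$ and $y$ are both infinite, the equation reduces to $1+z^2=0$, which has simple roots. The point with three infinite coordinates is not on the surface. By symmetry, the closure in $(\mathbb{P}^1)^3$ is a smooth surface of degree $(2,2,2)$, hence a K3 surface.

The real birational involutions $\iota_x,\iota_y,\iota_z$ are automorphisms, since a K3 surface is minimal. The holomorphic $2$-form is $dx\wedge dy\wedge dz/dN$. There are no real points at infinity, and on $\R^3$ we have
$$N\geq x^2+y^2+z^2+x^2y^2-xyz\geq x^2+y^2+\tfrac34z^2 .$$
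For small $c$ the whole real locus is therefore $S_c$, and Proposition \ref{Main} applies. \qed

\begin{thebibliography}{FGLM}

\bibitem[Br]{Br} R. J. Brown, \emph{Anosov mapping class actions on the $SU(2)$-representation variety of a punctured torus}, Ergodic Theory Dynam. Systems 18 (1998), 539--554.

\bibitem[DN]{DN} C. Dawson and M. Nielsen, \emph{The Solovay--Kitaev algorithm}, Quantum Inf. Comput. 6 (2006), 81--95.

\bibitem[FGLM]{FGLM} G. Forni, W. Goldman, S. Lawton and C. Matheus, \emph{Non-ergodicity on $SU(2)$ and $SU(3)$ character varieties of the once-punctured torus}, arXiv:2206.14183.

\bibitem[FM]{FM} L. Funar and J. March\'e, \emph{The first Johnson subgroups act ergodically on $SU_2$-character varieties}, J. Differential Geom. 95 (2013), 407--418.

\bibitem[Ge]{Ge} M. Gerber, \emph{Conditional stability and real analytic pseudo-Anosov maps}, Mem. Amer. Math. Soc. 54 (1985), no. 321.

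\bibitem[GK]{GK} M. Gerber and A. Katok, \emph{Smooth models of Thurston's pseudo-Anosov maps}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 173--204.

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e}, Bol. Soc. Brasil. Mat. 24 (1993), 137--178.

\bibitem[Go]{Go} W. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997), 475--507.

\bibitem[GX]{GX} W. Goldman and E. Xia, \emph{Action of the Johnson--Torelli group on representation varieties}, Proc. Amer. Math. Soc. 140 (2012), 1449--1457.

\bibitem[Ka]{Ka} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979), 529--547.

\bibitem[KB]{KB} A. Katok, with the collaboration of K. Burns, \emph{Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems}, Ergodic Theory Dynam. Systems 14 (1994), 757--785.

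\bibitem[Le]{Le} J. Lewowicz, \emph{Lyapunov functions and topological stability}, J. Differential Equations 38 (1980), 192--209.

\bibitem[MW]{MW} J. March\'e and M. Wolff, \emph{Transitivity of normal subgroups of the mapping class group on character varieties}, arXiv:2203.10946.

\bibitem[Mc]{Mc} C. McMullen, \emph{Dynamics on K3 surfaces: Salem numbers and Siegel disks}, J. Reine Angew. Math. 545 (2002), 201--233.

\bibitem[OAI]{OAI} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint (2026), github.com/openai/math.

\bibitem[RR]{RR} J. Rebelo and R. Roeder, \emph{Dynamics of groups of automorphisms of character varieties and Fatou/Julia decomposition for Painlev\'e 6}, Indiana Univ. Math. J. 73 (2024).

\bibitem[Sa]{Sa} F. Saadi, \emph{Non-ergodicity on the $SU(2)$-character varieties}, arXiv:2404.00372.

\bibitem[Sl]{Sl} S. Slijep\v{c}evi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.

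\bibitem[W]{W} M. Wojtkowski, \emph{Invariant families of cones and Lyapunov exponents}, Ergodic Theory Dynam. Systems 5 (1985), 145--161.

\end{thebibliography}

\end{document}
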